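\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\DD}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ass}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Existence of large-amplitude quasilinear\\ relaxation shock profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
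We construct relaxation profiles, possibly containing subshocks, for shocks of arbitrary amplitude in general quasilinear systems with a convex entropy. The hypotheses are a linking condition on the equilibrium system and coercivity of the entropy dissipation. The profile ODE may degenerate. The profile is an ordinary weak solution unless a continuum of contact discontinuities travels with the shock, in which case it may be a Young measure on the contact states. We deduce existence at every Mach number for multi-temperature mixtures of any number of gases, and for maximum-entropy closures of every order of the hard-sphere Boltzmann equation on a large ball of velocities. Generic closures have no contact states. As the order increases, the closure profiles converge along a subsequence to a shock profile of the kinetic equation.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the existence of traveling waves
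\begin{equation}\label{tw}
U(x,t)=\bar U(x-st),\qquad \bar U(\pm\infty)=U_\pm,
\end{equation}
of a quasilinear relaxation system
\begin{equation}\label{sys0}
U_t+\mathcal F(U)_x=\begin{pmatrix}0\\ \mathcal G(U)\end{pmatrix},\qquad U\in\RR^n\times\RR^r,
\end{equation}
when nothing is assumed about the size of $U_+-U_-$. The end states are equilibria that form a shock for the $n$ conservation laws. The main examples come from kinetic theory. There $n$ is small, $r$ can be as large as one likes, and a standard test of a model is the structure it predicts for a strong shock.

Weak shocks are well understood. Profiles were constructed in \cite{YZ,MaZ} when $s$ is not a characteristic speed of \eqref{sys0}. This restriction was lifted in special cases in \cite{DY} and for semilinear systems in \cite{MZ}. M\'etivier, Texier and Zumbrun \cite{MTZ}, motivated by moment closures, lifted it for general quasilinear systems by a Nash--Moser iteration about the Chapman--Enskog approximation. Weak Boltzmann shocks are treated in \cite{CN,LY}. All these constructions are perturbative.

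Strong shocks behave differently. Boillat and Ruggeri \cite{BR} showed that no smooth profile can travel faster than all characteristic speeds of the state ahead of it. Discontinuities, called \emph{subshocks}, can also form at lower speeds, and there can be several \cite{CMR}. One must therefore solve a singular ODE in the weak sense, with jumps whose number and position are unknown. This has been done for $2\times2$ systems \cite{Li} and for particular models with a phase space of low dimension, for instance \cite{Ca,LM,YaZ}; see \cite{Ba} for a recent account. For mixtures with several subshocks and for closures of high order, the work known to us is mainly numerical \cite{CMR,Cai}. We know of no general existence theorem at large amplitude.

Theorem \ref{main} is such a theorem. It holds in any dimension and makes no assumption on the characteristic speeds along the wave. We verify its hypotheses at every Mach number for multi-temperature mixtures (Theorem \ref{thmix}) and for maximum-entropy closures of the hard-sphere equation with bounded velocities (Theorem \ref{thclos}). The main estimates for closures do not depend on the number of moments. They also give convergence of the moment method for strong shocks (Theorem \ref{thconv}).

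The proof adds a viscosity and treats the integrated flux as an independent unknown. The entropy flux then becomes a Lyapunov function having the form of a Lagrange multiplier functional, whose constraint set is the equilibrium manifold. A topological obstruction in the $n$-dimensional equilibrium problem therefore lifts to the full problem and forces a connecting orbit. The entropy dissipated along this orbit is fixed by the end states, and this is enough to remove the viscosity.

Several ingredients are borrowed. Entropy variables and topological methods for large \emph{viscous} shocks go back to Godunov \cite{Go}, Conley and Smoller \cite{Sm}, and Mock \cite{Mo}. Our degree argument is a form of linking \cite{Ra}, and gradient flows of Lagrange multiplier functionals are studied in \cite{SX}. Lemma \ref{trap} uses the energy cost of a jump between isolated critical points, as in \cite{AR}. Arkeryd and Nouri \cite{AN} used entropy dissipation to control particles with small normal velocity in steady kinetic problems.

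We do not prove uniqueness, stability, decay rates, or finiteness of the number of subshocks. For closures the velocities stay in a fixed large ball. For the exactly polynomial closures we obtain a profile in the relaxed sense of Definition \ref{defprof}. It is an ordinary profile if there are no contact states, a condition that we prove only for generic closures.

\section{Model, assumptions, and the equilibrium system}

If \eqref{sys0} has a strictly convex entropy $S$, then in the variables $w=\nabla S(U)$ it takes the form \cite{Go,FL}
\begin{equation}\label{sys}
\partial_t\nabla\psi^0(w)+\partial_x\nabla\psi^1(w)=q(w),\qquad \nabla^2\psi^0>0 .
\end{equation}
We start from \eqref{sys}, with $\psi^0,\psi^1,q$ smooth on an open convex set $\Omega\subset\RR^N$, $N=n+r$.

\begin{ass}[Dissipation]\label{A1}
There is an $n$-dimensional subspace $E$ such that $q$ takes values in $E^\perp$, and $D(w):=-w\cdot q(w)$ is nonnegative and vanishes exactly on $\Omega_0:=\Omega\cap E$.
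\end{ass}

Then $q=0$ on $\Omega_0$, since for $w\in\Omega_0$ and any $z$ we have $tz\cdot q(w+tz)\le0$ for small $t$ of either sign. Put
\[
\psi=\psi^1-s\psi^0,\qquad F=\nabla\psi,\qquad \cH(w)=w\cdot F(w)-\psi(w).
\]
These are the potential, flux and entropy flux in the frame of the wave. The profile equation and entropy inequality read
\begin{equation}\label{ode}
F(w)'=q(w),\qquad \cH(w)'\le -D(w).
\end{equation}
The matrix $dF(w)$ is singular wherever $s$ is a characteristic speed.

Let $\Pi$ be the orthogonal projection onto $E$. Fix $w_-\in\Omega_0$, and set $p_-=F(w_-)$, $j=\Pi p_-$ and
\[
h(u)=u\cdot j-\psi(u),\qquad u\in\Omega_0 .
\]
The critical points of $h$ are the equilibria satisfying the Rankine--Hugoniot relation $\Pi F(u)=j$, and $h=\cH$ at these points. The negative eigenvalues of $\nabla^2h$ count the characteristic speeds of the equilibrium system that exceed $s$. Let $w_+$ be a second critical point, and write $h_\pm=h(w_\pm)$.

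\begin{ass}[The equilibrium shock]\label{A2}
\textup{(i)} $\nabla^2h(w_-)$ is invertible. Denote by $E_\pm$ its positive and negative subspaces.

\textup{(ii)} There are a closed ball $\BB$ of dimension $\dim E_++1$, a continuous map $\gamma:\BB\to\Omega_0$, and $b_0\in\partial\BB$, such that $\gamma(b_0)=w_-$ and $h\circ\gamma>h_-$ on $\partial\BB\setminus\{b_0\}$. Near $b_0$ the map $\gamma|_{\partial\BB}$ is $C^1$, and its differential at $b_0$ has range $E_+$.

\textup{(iii)} We have $h_+<h_-$. With $h_*=\min h\circ\gamma$, no critical point other than $w_\pm$ has its value in $[h_*,h_-]$.
\end{ass}

\begin{rem}\label{extreme}
In gas dynamics the upstream state is supersonic: all equilibrium speeds at $w_-$ exceed $s$. Then $E_+=\{0\}$, $\BB$ is a segment, and (ii) says only that $\sup h>h_-$.
\end{rem}

\begin{ass}[Coercivity]\label{A3}
There are a smooth complete Riemannian metric $|\cdot|_w$ on $\Omega$ and $\eta>0$ such that, with
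\[
\omega(w)=\max\{(F(w)-p_-)\cdot\varphi:\ \varphi\in E,\ |\varphi|_w=1\},\qquad \Sigma=\{\omega\le\eta\},
\]
\textup{(i)} the sets $\{w\in\Sigma: D(w)\le L\}$ are compact, and

\noindent\textup{(ii)} for every $\kappa>0$ there is $C_\kappa$ with $|q|\le\kappa D+C_\kappa$ on $\Sigma$.
\end{ass}

This assumption concerns only states whose conserved fluxes are close to those of the shock.

We call $w$ a \emph{contact state} if $\Pi F(w)=j$ and $w$ is not an isolated point of $F^{-1}(F(w))$. Crossing the set $\{\det dF=0\}$ at a fold, for example, produces no contact states. When they do occur, we can use the following global analogue of the Kawashima genuine coupling condition.

\begin{ass}[Genuine coupling]\label{A4}
The function $\psi$ is real analytic, $|w|\le C(1+D(w))$ on contact states, and
$(w-\tilde w)\cdot(q(w)-q(\tilde w))<0$
for distinct contact states having the same values of $F$ and of $\cH$.
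\end{ass}

\begin{defi}\label{defprof}
A \emph{relaxed profile} from $w_-$ to $w_+$ consists of a measurable family $(\nu_x)_{x\in\RR}$ of probability measures on $\Omega$, a locally absolutely continuous function $p:\RR\to p_-+E^\perp$, and a nonincreasing function $\bar H$, such that:

(i) for a.e.\ $x$, $F=p(x)$ and $\cH=\bar H(x)$ on $\supp\nu_x$;

(ii) $p'=\int q\,d\nu_x$ and $\bar H'\le-\int D\,d\nu_x$ in the sense of distributions;

(iii) $(p,\bar H)\to(F(w_\pm),h_\pm)$ as $x\to\pm\infty$, and $\int_{\pm x>0}\nu_x(\Omega\setminus\cO)\,dx<\infty$ for every neighborhood $\cO$ of $w_\pm$.

It is a \emph{profile} if $\nu_x=\delta_{w(x)}$ a.e. In that case (i) and (ii) say that $w$ is a weak solution of \eqref{ode}.
\end{defi}

\section{Two classes of examples}

In both examples we work in the frame of the shock, so that $s=0$.

\subsection{Multi-temperature mixtures}\label{smix}

Consider two or more ideal gases, with densities $\rho_\alpha$, velocities $u_\alpha$, temperatures $T_\alpha$, pressures $P_\alpha=R_\alpha\rho_\alpha T_\alpha$ and specific total energies $e_\alpha=c_\alpha T_\alpha+u_\alpha^2/2$. Here $R_\alpha,c_\alpha>0$ are constants. The equations are
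\begin{equation}\label{mix}
\begin{aligned}
\partial_t\rho_\alpha+\partial_x(\rho_\alpha u_\alpha)&=0,\\
\partial_t(\rho_\alpha u_\alpha)+\partial_x(\rho_\alpha u_\alpha^2+P_\alpha)&=\sum_\beta\rho_\alpha\rho_\beta\, a_{\alpha\beta}(u_\beta-u_\alpha),\\
\partial_t(\rho_\alpha e_\alpha)+\partial_x((\rho_\alpha e_\alpha+P_\alpha)u_\alpha)&=\sum_\beta\rho_\alpha\rho_\beta\big(a_{\alpha\beta}u_{\alpha\beta}(u_\beta-u_\alpha)+b_{\alpha\beta}(T_\beta-T_\alpha)\big).
\end{aligned}
\end{equation}
The coefficients $a_{\alpha\beta}=a_{\beta\alpha}$ and $b_{\alpha\beta}=b_{\beta\alpha}$ are smooth functions of the state, bounded above and below by positive constants. Also $u_{\alpha\beta}=\lambda_{\alpha\beta}u_\alpha+\lambda_{\beta\alpha}u_\beta$, where the $\lambda_{\alpha\beta}$ are positive constants with $\lambda_{\alpha\beta}+\lambda_{\beta\alpha}=1$.

With $S_\alpha=c_\alpha\log T_\alpha-R_\alpha\log\rho_\alpha$, the entropy is $-\sum\rho_\alpha S_\alpha$. The entropy variables are $w_\alpha=(w_{\alpha1},u_\alpha/T_\alpha,-1/T_\alpha)\in\RR^2\times(-\infty,0)$, and
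\[
\psi=\sum R_\alpha\rho_\alpha u_\alpha,\qquad \cH=-\sum\rho_\alpha u_\alpha S_\alpha,
\]
\begin{equation}\label{Dmix}
D=\sum_{\alpha<\beta}\rho_\alpha\rho_\beta\Big(a_{\alpha\beta}\Big(\frac{\lambda_{\beta\alpha}}{T_\alpha}+\frac{\lambda_{\alpha\beta}}{T_\beta}\Big)(u_\alpha-u_\beta)^2+b_{\alpha\beta}\frac{(T_\alpha-T_\beta)^2}{T_\alpha T_\beta}\Big).
\end{equation}
So Assumption \ref{A1} holds, the equilibria being the states with a common velocity and temperature. At fixed composition these form a polytropic gas with exponent $\gamma_*=1+\sum\rho_\alpha R_\alpha/\sum\rho_\alpha c_\alpha$.

\subsection{Moment closures}

Let $K=\{v\in\RR^3:|v|\le R\}$, and write $\la\cdot\ra$ for integration over $K$. All functions of $v$ are \emph{axisymmetric}, that is, invariant under rotations about the $v_1$ axis. For $v,v_*\in K$ and $\sigma\in S^2$ put
\[
g=\frac{v+v_*}2,\qquad \ell=\frac{|v-v_*|}2,\qquad v'=g+\ell\sigma,\qquad v_*'=g-\ell\sigma .
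\]
The collision is \emph{admissible} if $v',v_*'\in K$. Let $d\pi=2\ell\,\mathbf 1_{\rm adm}\,dv\,dv_*\,d\sigma$, with $d\sigma$ normalized. This measure is invariant under the exchange of incoming and outgoing pairs. With the usual abbreviations and $\Delta\varphi=\varphi'+\varphi_*'-\varphi-\varphi_*$, the hard-sphere operator on $K$ and its dissipation are given by
\begin{align*}
\la\varphi Q(f)\ra&=\frac12\int\Delta\varphi\,ff_*\,d\pi=\frac14\int\Delta\varphi\,(ff_*-f'f_*')\,d\pi,\\
D(f)&=\frac14\int(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'}\,d\pi .
\end{align*}

A \emph{closure} is a finite-dimensional space $V$ of functions that are real analytic near $K$, containing $E={\rm span}\{1,v_1,|v|^2\}$ as a proper subspace. Its maximum-entropy moment system \cite{Le} is
\begin{equation}\label{mom}
\partial_t\la\varphi e^w\ra+\partial_x\la v_1\varphi e^w\ra=\la\varphi Q(e^w)\ra\quad\text{for all }\varphi\in V,\qquad w\in V .
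\end{equation}
Levermore's hierarchy corresponds to spaces of polynomials. On all of $\RR^3$ its higher members are singular at equilibrium \cite{Ju}, which is the reason for bounding the velocities.

System \eqref{mom} has the form \eqref{sys}, with $\Omega=V$, $\psi^0=\la e^w\ra$, $\psi^1=\la v_1e^w\ra$ and $D(w)=D(e^w)$. If $D(w)=0$, then $\Delta w=0$ on small collision spheres. Taylor expansion shows that $\nabla_v^2w$ is a multiple of the identity at each point, so $w\in E$. Thus Assumption \ref{A1} holds.

\section{Statement of the main theorems}

Let $\cK=\{w\in\Omega:\ \Pi F(w)=j,\ h_+\le\cH(w)\le h_-\}$.

\begin{theo}\label{main}
Under Assumptions \ref{A1}, \ref{A2} and \ref{A3} there is a relaxed profile from $w_-$ to $w_+$. For a.e.\ $x$, the measure $\nu_x$ is either a Dirac mass or supported on contact states. Moreover:

\textup{(a)} Under Assumption \ref{A4}, it is a profile.

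\textup{(b)} If there are no contact states, it is a profile $w$, and $w(x)\to w_\pm$ as $x\to\pm\infty$. Outside a compact null set $\cN$, which is empty if $\cK$ is compact, $w$ has one-sided limits in $\Omega$ at every point. Its discontinuities there are at most countable, and each is an entropy-dissipating subshock:
\[
F(w(x+))=F(w(x-)),\qquad \cH(w(x+))<\cH(w(x-)).
\]
Near each point of continuity at which $dF(w)$ is invertible, $w$ is smooth.
\end{theo}

\begin{rem}
Subshocks cannot be excluded \cite{BR}. On $\cK$ we have
\[
0\ge\cH(w)-h_-=\tfrac12dF(w_-)(w-w_-)\cdot(w-w_-)+O(|w-w_-|^3).
\]
If $dF(w_-)>0$, then $w_-$ is isolated in $\cK$ and no continuous profile exists.
\end{rem}

\begin{theo}\label{thmix}
For the mixture \eqref{mix}, let $w_-$ be any equilibrium with Mach number greater than one, flowing to the right, and let $w_+$ be its Rankine--Hugoniot partner. There is a profile from $w_-$ to $w_+$ with values in a compact subset of $\Omega$. It has all the properties in Theorem \ref{main}(b), with $\cN=\emptyset$.
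\end{theo}

Next fix an upstream Maxwellian of any Mach number greater than one:
\[
M_-=e^{w_-}=\frac{\rho_-}{(2\pi T_-)^{3/2}}\exp\Big(-\frac{|v-(u_-,0,0)|^2}{2T_-}\Big),\qquad u_->\sqrt{5T_-/3}.
\]

\begin{theo}\label{thclos}
There is $R_0$, depending only on $M_-$, such that the following holds for $R\ge R_0$.

\textup{(a)} Exactly one other axisymmetric Maxwellian $M_+=e^{w_+}$ has the same fluxes of mass, momentum and energy on $K$ as $M_-$. As $R\to\infty$ it tends to the classical downstream state.

\textup{(b)} Every closure $V$ satisfies Assumptions \ref{A1}--\ref{A3}. Hence \eqref{mom} has a relaxed profile from $w_-$ to $w_+$, and $\int e^w d\nu_x$ belongs to $L^1_{\rm loc}(\RR;L^1(K))$.

\textup{(c)} In every dimension, a generic closure has no contact states, so Theorem \ref{main}(b) applies to it. Here generic means residual, in the sense of Appendix \ref{app}. In particular such closures exist arbitrarily close to every polynomial closure.
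\end{theo}

\begin{theo}\label{thconv}
Fix $R\ge R_0$. Let $V_k$ be closures such that every axisymmetric polynomial is a $C^2(K)$ limit of elements of $V_k$. Let $\nu^k$ be relaxed profiles from $w_-$ to $w_+$, and put $f^k=\int e^wd\nu^k_x$. After translation and passage to a subsequence, $f^k$ converges weakly as a measure on $\RR\times K$ to a nonnegative $f\in L^1_{\rm loc}(\RR;L^1(K))$. This limit is a Boltzmann shock profile: for every axisymmetric polynomial $\varphi$,
\[
\frac d{dx}\la v_1\varphi f\ra=\la\varphi Q(f)\ra,\qquad \lim_{x\to\pm\infty}\la v_1\varphi f\ra=\la v_1\varphi M_\pm\ra .
\]
\end{theo}

\section{Outline of the proof}

\subsection{The viscous system}

Let $G(w)$ be the matrix of the metric and $|\cdot|_{w,*}$ the dual norm. For $p\in p_-+E^\perp$ we have
\begin{equation}\label{om}
\omega(w)\le|F(w)-p|_{w,*}.
\end{equation}
Choose a smooth function $\zeta:\Omega\to[0,1]$ equal to $1$ where $\omega\le\eta/2$ and to $0$ where $\omega\ge\eta$. Then
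\begin{equation}\label{zq}
|\zeta q|\le\kappa\,\zeta D+C_\kappa\quad\text{on all of }\Omega .
\end{equation}
On $\Omega\times(p_-+E^\perp)$ consider the nondegenerate system
\begin{equation}\label{visc}
\eps G(w)w'=F(w)-p,\qquad p'=\zeta(w)q(w).
\end{equation}
The function $H(w,p)=w\cdot p-\psi(w)$ has two properties on which the proof rests:
\begin{gather}
-H'=\eps^{-1}|F(w)-p|_{w,*}^2+\zeta D=\eps|w'|_w^2+\zeta D,\label{lyap}\\
H(w,p)=h(w)\quad\text{for all $p$, whenever }w\in\Omega_0.\label{Hh}
\end{gather}
Put $h_0=(h_-+h_+)/2$ and $C_0=h_--h_+$.

\begin{prop}\label{orbit}
We have $h_*\le h_+$. For each $\eps\in(0,1)$, system \eqref{visc} has a solution $(w^\eps,p^\eps)$ on $[-1/\eps,\infty)$ along which $H^\eps=H(w^\eps,p^\eps)$ lies in $[h_+,h_-]$, with $H^\eps(0)=h_0$.
\end{prop}

\begin{prop}\label{limit}
Along a sequence $\eps\to0$, $p^\eps\to p$ locally uniformly, $H^\eps\to\bar H$ pointwise, and $w^\eps$ generates a Young measure $\nu$. The triple $(\nu,p,\bar H)$ is a relaxed profile.
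\end{prop}

Let $\cS\subset\RR\times\cK$ be the support of $dx\otimes\nu_x$, and let $\cS_x$ be its sections. Then $F=p(x)$ on $\cS_x$ for every $x$, and $\supp\nu_x\subset\cS_x$ for a.e.\ $x$.

\begin{lem}\label{trap}
Let $w_0$ be isolated in $F^{-1}(p_0)$. Let $B$ be a sufficiently small closed ball centered at $w_0$, and $B'$ the concentric open ball of half the radius. There is $\kappa>0$ with the following property. If $J$ is an open interval on which $|p-p_0|\le\kappa$ and $\bar H$ varies by at most $\kappa$, and if $\cS$ meets $J\times B'$, then $\cS_x\subset B$ for all $x\in J$.
\end{lem}

These statements are proved in Sections \ref{sorbit} and \ref{slimit}. We first deduce the main theorem from them.

\subsection{Proof of Theorem \ref{main}}

Proposition \ref{limit} gives the relaxed profile. Suppose that $\bar H$ is continuous at $x_0$ and that $\cS_{x_0}$ contains a state $w_0$ which is not a contact state. Lemma \ref{trap}, with $B$ arbitrarily small, shows that
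\begin{equation}\label{cont}
\cS_{x_0}=\{w_0\},\qquad \cS_x\text{ shrinks to $w_0$ as }x\to x_0 .
\end{equation}
Since $\bar H$ has only countably many jumps, the stated alternative for $\nu_x$ follows.

\emph{Proof of (a).} For a.e.\ $x_0$, the functions $p$ and $\bar H$ are differentiable at $x_0$, with
\begin{equation}\label{ae}
p'(x_0)=\int q\,d\nu_{x_0},\qquad \bar H'(x_0)\le\int w\cdot q\,d\nu_{x_0}.
\end{equation}
Let $w_0\in\supp\nu_{x_0}\subset\cS_{x_0}$. There are points $(x_k,w_k)\to(x_0,w_0)$ with $x_k\ne x_0$, $F(w_k)=p(x_k)$ and $\cH(w_k)=\bar H(x_k)$. With $\Psi(w)=\psi(w)-p(x_0)\cdot w$ we get
\[
\bar H(x_k)-\bar H(x_0)=w_k\cdot(p(x_k)-p(x_0))-(\Psi(w_k)-\Psi(w_0)).
\]
The \L ojasiewicz inequality for analytic functions \cite{BM} states that $|\Psi(w)-\Psi(w_0)|\le C|\nabla\Psi(w)|^{1+\theta}$ near $w_0$, for some $\theta>0$. Since $\nabla\Psi(w_k)=p(x_k)-p(x_0)=O(|x_k-x_0|)$, we find $\bar H'(x_0)=w_0\cdot p'(x_0)$.

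If $\nu_{x_0}$ is supported on contact states, then $w$ is $\nu_{x_0}$-integrable by Assumption \ref{A4}. Integrating in $w_0$ and using \eqref{ae} gives
\[
\iint(w-\tilde w)\cdot(q(w)-q(\tilde w))\,d\nu_{x_0}(w)\,d\nu_{x_0}(\tilde w)\ge0 .
\]
By Assumption \ref{A4}, $\nu_{x_0}$ is a Dirac mass.

\emph{Proof of (b).} Now $\nu_x=\delta_{w(x)}$ a.e., and we choose $w(x)\in\cS_x$ whenever this set is nonempty. Lemma \ref{trap} on half-lines, together with Definition \ref{defprof}(iii), gives $w(x)\to w_\pm$. Let $\cN$ be the set of points having no neighborhood over which the sections $\cS_x$ stay in a compact subset of $\Omega$. It is closed and bounded, it is null by \eqref{cont}, and it is empty if $\cK$ is compact.

If $x_0\notin\cN$, some $(x_0,w_0)$ is a limit of points of $\cS$ with $x>x_0$. Lemma \ref{trap} on short intervals $(x_0,x_0+\tau)$ gives $w(x_0+)=w_0$. The left limit exists for the same reason. Clearly $F(w(x_0\pm))=p(x_0)$ and $\cH(w(x_0\pm))=\bar H(x_0\pm)$. By \eqref{cont}, $w$ can jump only where $\bar H$ does. Finally, near a point of continuity where $dF$ is invertible, $w=F^{-1}(p)$ for a local inverse, and $p'=q(F^{-1}(p))$ is a smooth ODE. \qed

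\section{Existence for the viscous problem}\label{sorbit}

We prove Proposition \ref{orbit}. Fix $\eps$.

\emph{Step 1: a global flow.} Multiply the vector field of \eqref{visc} by $\chi(H)$, where $0\le\chi\le1$ is smooth, equals $1$ on $[h_*-\frac12,\infty)$ and vanishes on $(-\infty,h_*-1]$. Along the new flow $H$ is nonincreasing and bounded below. By \eqref{lyap}, $\eps\int|w'|_w^2$ is at most the total decrease of $H$. Since the metric is complete, $w$ stays in a compact subset of $\Omega$ on bounded intervals, and then $p$ is bounded there too. So the new flow is defined for all $x\ge0$.

\emph{Step 2: a disc of initial data.} Let $X=E_-\oplus E^\perp$, so that $\RR^N=X\oplus E_+$. For small $y\in X$, let $w(x;y)$ and $H(x;y)$ refer to the orbit starting at
\[
w=w_-+y,\qquad p=p_--L(1-\Pi)y .
\]
Then
\[
H(0;y)=h_--\tfrac12\,dF(w_-)y\cdot y-L|(1-\Pi)y|^2+O(|y|^3).
\]
The form $dF(w_-)$ is positive on $E_-$. Hence for $L$ large and every small $\varrho>0$, the disc $\DD=\{y\in X:|y|\le\varrho\}$ satisfies
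\begin{equation}\label{below}
H(x;y)<h_-\quad\text{for }y\in\DD\setminus\{0\},\ x\ge0 .
\end{equation}

\emph{Step 3: some $y\in\partial\DD$ has $H(x;y)\ge h_*$ for all $x\ge0$.} Suppose not. By compactness and monotonicity there is $x_1$ such that $H(x_1;y)<h_*$ for all $y\in\partial\DD$. Take a continuous $\lambda:\DD\to[0,x_1]$ that vanishes near $0$ and equals $x_1$ on $\partial\DD$. Define
\[
\Phi(y,b)=w(\lambda(y);y)-\gamma(b)\in\RR^N\quad\text{on }\partial(\DD\times\BB).
\]
The domain is a topological sphere of dimension $N$. At a zero of $\Phi$, \eqref{Hh} gives $H(\lambda(y);y)=h(\gamma(b))$. This is impossible on $\partial\DD\times\BB$, where the left side is less than $h_*$. On $\DD\times\partial\BB$, by \eqref{below} and Assumption \ref{A2}(ii), it forces $(y,b)=(0,b_0)$.

Near that point $\Phi=w_-+y-\gamma(b)$, and its differential is invertible because $X\oplus E_+=\RR^N$. So $\Phi$ has exactly one zero, of local degree $\pm1$. But every map from an $N$-sphere to $\RR^N$ has total degree zero. This contradiction proves the claim.

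\emph{Step 4: the end of the orbit.} The orbit found in Step 3 solves \eqref{visc}, and the right side of \eqref{lyap} is integrable along it. So it tends to zero along some sequence $x_k\to\infty$. By \eqref{om} and Assumption \ref{A3}(i), a subsequence of $(w,p)(x_k)$ converges to a point $(u,F(u))$ with $D(u)=\omega(u)=0$. Thus $u$ is a critical point of $h$, and $h(u)=H(\infty)\in[h_*,h_-)$. Assumption \ref{A2}(iii) gives $u=w_+$.

Hence $H$ decreases to $h_+\ge h_*$, and for small $\varrho$ it takes the value $h_0$. Since $(w_-,p_-)$ is a rest point, the time needed to reach $h_0$ exceeds $1/\eps$ when $\varrho$ is small enough. A translation completes the proof. \qed

\section{The vanishing viscosity limit}\label{slimit}

\begin{proof}[Proof of Proposition \ref{limit}]
By \eqref{lyap},
\begin{equation}\label{budget}
\int\big(\eps^{-1}|F(w^\eps)-p^\eps|_{w^\eps,*}^2+(\zeta D)(w^\eps)\big)\,dx\le C_0 .
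\end{equation}
Together with \eqref{om}, this shows that $w^\eps(x)$ lies in the compact set $\{\omega\le\eta/2,\ D\le L\}$ for all $x$ outside a set of measure $C_0/L+4\eps C_0/\eta^2$. So, as $\eps\to0$, a subsequence generates a Young measure consisting of probability measures on $\Omega$. The same bounds show that $p^\eps$ is bounded at some point of $[0,1]$.

By \eqref{zq}, $\int_A|(p^\eps)'|\le\kappa C_0+C_\kappa|A|$ for every measurable set $A$ and every $\kappa>0$. Thus $(p^\eps)'=(\zeta q)(w^\eps)$ is uniformly integrable. The theorems of Ascoli and Helly give the limits $p$ and $\bar H$.

By \eqref{budget}, $F(w^\eps)-p^\eps\to0$ in measure on bounded intervals. Since $H^\eps=w^\eps\cdot p^\eps-\psi(w^\eps)$, we obtain part (i) of Definition \ref{defprof}. In particular $\supp\nu_x\subset\cK$, where $\zeta=1$. Part (ii) follows from uniform integrability for $p$, and from \eqref{lyap} and Fatou's lemma for $\bar H$.

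It remains to prove (iii). On $\cK$ the function $D$ has compact sublevel sets. It vanishes only at $w_\pm$, because $h_*\le h_+$. So $D$ is bounded below on $\cK$ outside any neighborhood of $\{w_-,w_+\}$. Since $\iint D\,d\nu_xdx\le C_0$, it follows that
\[
\int\nu_x\big(\Omega\setminus(\cO_-\cup\cO_+)\big)\,dx<\infty
\]
for all neighborhoods $\cO_\pm$ of $w_\pm$. For $x<0$ we have $\bar H\ge h_0>h_+$, so $\nu_x(\cO_+)=0$ if $\cO_+$ is small. The same argument applies for $x>0$, and this proves the integral condition in (iii).

In particular, every unit interval far enough to the left contains a point $x$ with $(p,\bar H)(x)\in(F,\cH)(\cO_-)$. The lower bound on $D$, the identity $q(w_\pm)=0$ and Assumption \ref{A3}(ii) also give $|q|\le\kappa+C_\kappa D$ on $\cK$ for every $\kappa>0$. Therefore $\int_x^{x+1}|p'|\to0$ as $|x|\to\infty$. This gives the limits of $p$ and $\bar H$ at $-\infty$, and likewise at $+\infty$.
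\end{proof}

\begin{proof}[Proof of Lemma \ref{trap}]
On the compact shell $B\setminus B'$ we have $F\ne p_0$. So $|F(w)-\tilde p|_{w,*}\ge c>0$ there for all $\tilde p$ close to $p_0$. By \eqref{lyap},
\[
-H'\ge|w'|_w\,|F(w)-p|_{w,*}.
\]
Hence there is $\kappa>0$, independent of $\eps$, such that a solution of \eqref{visc} with $|p-p_0|\le2\kappa$ cannot cross the shell, in either direction, unless $H$ drops by more than $2\kappa$.

Let $J'\subset J$ be a compact interval such that $\cS$ meets ${\rm int}\,J'\times B'$. For small $\eps$ in our sequence, $w^\eps$ takes a value in $B'$ on $J'$. On this interval $|p^\eps-p_0|\le2\kappa$, and $H^\eps$ varies by at most $2\kappa$. So $w^\eps(J')\subset B$. Now let $\eps\to0$ and exhaust $J$.
\end{proof}

\section{Estimates for mixtures}

We prove Theorem \ref{thmix}. Denote the fluxes of $w_-$ by $j_\alpha=\rho_\alpha u_\alpha>0$, $j_M$ (total momentum) and $j_E$ (total energy), and put $j_\rho=\sum j_\alpha$.

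\emph{The equilibrium shock.} The $j_\alpha$ fix the composition of an equilibrium. The classical theory of polytropic gases then shows that $h$ has exactly the two critical points $w_\pm$, with $h_+<h_-$. At the equilibria $w_\alpha=(a,0,-1)$ we have $h=aj_\rho-j_E$, which is unbounded above. By Remark \ref{extreme}, Assumption \ref{A2} holds.

Let $u$, $e$ and $\theta=(\gamma_*-1)e$ be the upstream velocity, specific internal energy, and ratio of pressure to density. Since $u^2>\gamma_*\theta$,
\begin{equation}\label{warm}
2j_\rho j_E-j_M^2=j_\rho^2(2e-\theta^2/u^2)>0 .
\end{equation}

\emph{Coercivity.} Take the complete metric
\[
|\varphi|_w^2=\sum_\alpha\big(\varphi_{\alpha1}^2+\varphi_{\alpha2}^2+(1+T_\alpha)^2\varphi_{\alpha3}^2\big).
\]
On $\Sigma$, the mass fluxes and the total momentum flux differ from $j_\alpha$ and $j_M$ by $O(\eta)$. The total energy flux differs from $j_E$ by $O(\eta)(1+\max T_\alpha)$. For small $\eta$ it follows that, on $\Sigma$,
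\begin{equation}\label{mixb}
0<u_\alpha\le C,\qquad T_\alpha\le C,\qquad \rho_\alpha\ge c,\qquad \rho_\alpha T_\alpha\le C .
\end{equation}

For $\tau$ and $\eta$ small, no state in $\Sigma$ has $T_\alpha\le\tau$ and $|u_\alpha-u_\beta|\le\tau$ for all $\alpha,\beta$. Otherwise, letting $\tau,\eta\to0$, we would find a common limiting velocity $\bar u$ with $j_E=j_\rho\bar u^2/2$. Then $\bar u>0$, the densities would stay bounded, and $j_M=j_\rho\bar u$, contrary to \eqref{warm}.

Fix such $\tau$ and $\eta$. If $T_\alpha\le\tau/2$, some $\beta$ has $|u_\alpha-u_\beta|>\tau/2$ or $T_\beta>\tau$. In either case \eqref{Dmix} and \eqref{mixb} give $D\ge c\rho_\alpha/T_\alpha$. So a bound on $D$ bounds every $T_\alpha$ from below and every $\rho_\alpha$ from above. This is Assumption \ref{A3}(i). Considering separately small and large $T_\alpha$, we also get $\rho_\alpha\le\kappa D+C_\kappa$ for every $\kappa>0$.

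With $Z_{\alpha\beta}=|u_\alpha-u_\beta|+|T_\alpha-T_\beta|$, we have
\[
|q|\le C\sum\rho_\alpha\rho_\beta Z_{\alpha\beta},\qquad D\ge c\sum\rho_\alpha\rho_\beta Z_{\alpha\beta}^2/T_\beta .
\]
Young's inequality gives $|q|\le\kappa D+C_\kappa\sum\rho_\alpha\rho_\beta T_\beta\le\kappa D+C_\kappa'\sum\rho_\alpha$. Assumption \ref{A3}(ii) follows.

\emph{Conclusion.} When its mass flux is nonzero, the three fluxes of a single gas determine its state up to two possibilities. So there are no contact states. On $\cK$ we have $S_\alpha=c_\alpha\log T_\alpha+R_\alpha\log(u_\alpha/j_\alpha)$, and both terms are bounded above by \eqref{mixb}. Since $\sum j_\alpha S_\alpha=-\cH$ is bounded, they are also bounded below. Thus $\cK$ is compact, and Theorem \ref{main}(b) applies. \qed

\section{Estimates for moment closures}

Write $(j_0,j_1,j_2)=\la(v_1,v_1^2,v_1|v|^2)f\ra$. On $\RR^3$, a Maxwellian has fluxes $\rho(u,\,u^2+T,\,u(u^2+5T))$. Hence, for $R$ large, the fluxes of $M_-$ on $K$ lie in a compact set, independent of $R$, on which
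\begin{equation}\label{ND}
j_0>0,\qquad j_1^2<j_0j_2,\qquad j_2<R^2j_0 .
\end{equation}

\subsection{The end states}

\begin{lem}\label{ends}
For $R$ large, Theorem \ref{thclos}(a) and Assumption \ref{A2} hold.
\end{lem}

\begin{proof}
Let $f=\exp(a+bv_1-\beta|v|^2)$ have the same fluxes on $K$ as $M_-$. We show that $(a,b,\beta)$ stays in a compact subset of $\{\beta>0\}$ as $R\to\infty$.

Since $j_0>0$, we have $b>0$. The bounded quantity $j_2/j_0$ is the mean of $r^2$ for the probability density on $[0,R]$ proportional to
\[
r^2W(r)e^{-\beta r^2},\qquad W(r)=r\int_0^1t\sinh(brt)\,dt .
\]
As $t\sinh(brt)$ increases with $t$, we have $W'\ge bW/2$. If $\beta\le\beta_0$, the mean is therefore at least that for the density $r^2e^{-\beta_0r^2}$, which tends to $3/(2\beta_0)$ as $R\to\infty$. So $\beta$ is bounded below by a positive constant.

Put $u=b/(2\beta)$ and $T=1/(2\beta)$. The density increases for $r\le u/2$, so the mean is at least $\frac13\min(R,u/2)^2$. Thus $u$ is bounded. The mean is also at most its value $u^2+5T$ for $R=\infty$. If $T\to0$ along a sequence, then $u$ stays away from zero and $f$ concentrates at $(u,0,0)$. This would give $j_1^2/(j_0j_2)\to1$, contrary to \eqref{ND}. So $\beta$ is bounded, and the value of $j_1$ then bounds $a$.

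On compact subsets of $\{\beta>0\}$, the fluxes on $K$ converge in $C^1$ to the Euler fluxes. The Euler Rankine--Hugoniot equations have exactly two solutions. Neither is sonic, so both are nondegenerate. The implicit function theorem gives (a). The inequalities $h_+<h_-$ and $\nabla^2h(w_-)<0$ hold in the limit, and so persist for large $R$. Finally, on a constant function $a$ we have $h=aj_0$, which is unbounded above. Remark \ref{extreme} applies.
\end{proof}

From now on $R\ge R_0$ is fixed, and by scaling $v$ and $x$ we take $R=1$. Constants may depend on this scaling, but not on $V$.

\subsection{The basic estimate}

Put $y=1-|v|^2$ and $Y=y+y_*$. Since $|v'|^2=1-Y/2+2\ell g\cdot\sigma$, the admissible $\sigma$ form the band $4\ell|g\cdot\sigma|\le Y$. Its measure is
\begin{equation}\label{m}
m=\min\Big(1,\frac Y{4\ell|g|}\Big)\ge\frac Y2 .
\end{equation}
We use the elementary inequality familiar from \cite{DL}: for $A\ge2$,
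\begin{equation}\label{elem}
ff_*\le Af'f_*'+\frac2{\log A}(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'} .
\end{equation}
Below, $f$ is positive, continuous and axisymmetric on $K$. Set
\[
\Lambda=\int\ell^3ff_*\,d\pi=2\iint\ell^4m\,ff_*\,dv\,dv_* .
\]

\begin{lem}\label{spread}
For every $\kappa>0$, we have $\Lambda\le\kappa D(f)+C_\kappa\la v_1^2f\ra^2$.
\end{lem}

\begin{proof}
Call a collision \emph{good} if
\[
\min(|v_1'|,|v_{*1}'|)=\big||g_1|-\ell|\sigma_1|\big|\ge\theta\ell .
\]
We claim that, for some absolute constants $\theta>0$ and $C$,
\begin{equation}\label{good}
\Lambda\le C\int_{\rm good}\ell^3ff_*\,d\pi .
\end{equation}
On good collisions $\ell^4\le\theta^{-4}(v_1'v_{*1}')^2$. So \eqref{good} and \eqref{elem} give
\[
\Lambda\le CA\theta^{-4}\la v_1^2f\ra^2+\frac{C}{\log A}D(f),
\]
which proves the lemma.

To prove \eqref{good}, put $\tau=1/10$ and write $g=(g_1,g_\perp)$. Call the pair $(v,v_*)$ \emph{exceptional} if
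\[
m<\tau,\qquad |g_\perp|<\tau|g|,\qquad |g_1|<3\tau\ell .
\]
For any other pair, at least half of the admissible $\sigma$ are good when $\theta$ is small. There are three cases.

If $m\ge\tau$, it suffices to note that $|\sigma_1|$ is uniformly distributed on $[0,1]$, so the bad $\sigma$ have measure at most $2\theta$.

If $m<\tau$ and $|g_\perp|\ge\tau|g|$, slice the band into circles orthogonal to $g$. On each circle $\sigma_1$ is a constant plus a cosine of amplitude at least $\tau/2$. So the bad fraction is $O(\sqrt\theta)$.

If $m<\tau$ and $|g_\perp|<\tau|g|$, every admissible $\sigma$ has $|\sigma_1|\le2\tau$. When also $|g_1|\ge3\tau\ell$, all of them are good for $\theta\le\tau$.

Now take an exceptional pair. It has $|g|<4\tau$ and $Y=4\ell|g|m<16\tau^2$. The direction of $v-v_*$ is admissible, so $|v_1|,|v_{*1}|\le5\tau$. The distances $r,r_*$ of $v,v_*$ from the axis therefore satisfy $r^2,r_*^2\ge1-41\tau^2>(3/4)^2$.

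Rotate $v_*$ about the axis, and let $\alpha$ be its azimuth relative to $v$. This does not change $ff_*$, $g_1$ or $Y$, and
\[
|g_\perp|\ge\tfrac34|\cos(\alpha/2)|,\qquad \ell\ge\tfrac34|\sin(\alpha/2)| .
\]
Exceptional angles satisfy $|g_\perp|\le|g_1|$, so they form a set of measure at most $C|g_1|$. On this set $\ell^4m\le Y/|g_1|$. Their contribution to $\int\ell^4m\,d\alpha$ is thus at most $CY$. The angles in $[\pi/4,\pi/2]$ are not exceptional, and by \eqref{m} they contribute at least $cY$. So the pairs that are not exceptional carry a fixed fraction of $\Lambda$, and \eqref{good} follows.
\end{proof}

\begin{prop}\label{unif}
Let the fluxes of $f$ lie in a compact set on which \eqref{ND} holds. Then
\begin{equation}\label{lower}
\la yf\ra\ge c,\qquad \inf_{v_0\in\RR^3}\la|v-v_0|^4f\ra\ge c,
\end{equation}
and, for every $\kappa>0$ and $\varphi\in C^2(K)$,
\begin{equation}\label{key}
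\la f\ra\le\kappa D(f)+C_\kappa,\qquad |\la\varphi Q(f)\ra|\le\|\varphi\|_{C^2}\big(\kappa D(f)+C_\kappa\big).
\end{equation}
\end{prop}

\begin{proof}
We have $\la v_1yf\ra=j_0-j_2$ and, by axisymmetry, $\la v_1|v-v_0|^2f\ra\ge j_2-j_1^2/j_0$. Both right sides are positive. The Cauchy--Schwarz inequality and $0\le y\le1$ give \eqref{lower}.

By \eqref{m}, $16\Lambda$ is at least the product of the two quantities in \eqref{lower}. So each of them is at most $C\Lambda$. Split $K$ into three regions: $|v_1|\ge\frac12$; $y\ge\frac12$; and distance at least $\frac12$ from the axis. In the last region, the mean of $|v-v_0|^4$ over each circle about the axis is at least $1/16$. Therefore
\[
\la f\ra\le4j_1+2\la yf\ra+16\inf_{v_0}\la|v-v_0|^4f\ra\le C(1+\Lambda).
\]

Next, Taylor expansion at $g$ gives $|\Delta\varphi|\le C\|\varphi\|_{C^2}\ell^2$. Split the integral $\int\ell^2|ff_*-f'f_*'|\,d\pi$ according to whether $|\Delta\log f|\ge A\ell^2$ or not. The first part is at most $4D(f)/A$. In the second part $|ff_*-f'f_*'|\le C_A\ell^2ff_*$, so it is at most $C_A\Lambda$. Lemma \ref{spread} now gives both inequalities in \eqref{key}.
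\end{proof}

\subsection{Compactness}

We need a geometric fact.

\medskip
\noindent(G) \emph{Let $S\subset\RR^3\setminus\{v\}$ be connected and contain at least two points. Then the spheres with diameters $[v,v_*]$, $v_*\in S$, cover a nonempty open set.}
\medskip

Indeed, take two points of $S$ and the corresponding balls. The set of $\xi$ lying inside one ball and outside the other has interior points. For such $\xi$, the function $v_*\mapsto(\xi-v)\cdot(\xi-v_*)$ changes sign on $S$, and so vanishes somewhere.

\begin{lem}\label{supp}
Let $f_k$ be as in Proposition \ref{unif}, with $D(f_k)\le L$, and suppose $f_k\to\mu$ weakly as measures. Then $\supp\mu$ has interior points.
\end{lem}

\begin{proof}
Let $v\ne v_*$ belong to $\supp\mu$, and let $\sigma$ be such that $|v'|,|v_*'|<1$. We claim that $v'\in\supp\mu$. Let $\cO$ be a small closed ball about $v'$. Multiply \eqref{elem} by a continuous cutoff supported near $(v,v_*,\sigma)$, integrate with respect to $\pi$, and let $k\to\infty$. Since the masses are bounded, we get
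\[
0<c\le CA\,\mu(\cO)+8L/\log A,
\]
with $c$ independent of $A$. Taking $A$ large gives $\mu(\cO)>0$, and the claim follows.

By \eqref{lower}, $\supp\mu$ contains a point with $|v|<1$ and a second point. This pair has $Y>0$, so by the claim $\supp\mu$ contains a spherical cap in the open ball. Shrink the cap so that every sphere with a diameter joining two of its points lies in the open ball. These spheres also lie in $\supp\mu$, and (G) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thclos}]
Part (a) and Assumption \ref{A2} are Lemma \ref{ends}. For Assumption \ref{A3}, use any Euclidean metric on $V$, and take $\eta$ so small that the fluxes on $\Sigma$ lie in a compact set where \eqref{ND} holds. Then \eqref{key} gives Assumption \ref{A3}(ii), as well as the local integrability asserted in (b).

Suppose that $w_k\in\Sigma$, $D(w_k)\le L$ and $|w_k|\to\infty$. The masses are bounded by \eqref{key}. So we may assume that $e^{w_k}\to\mu$ weakly and $w_k/|w_k|\to\varphi\in V\setminus\{0\}$. The mass bound forces $\varphi\le0$, and $e^{w_k}\to0$ locally uniformly on $\{\varphi<0\}$. Hence $\supp\mu\subset\{\varphi=0\}$. This set has no interior because $\varphi$ is analytic, contradicting Lemma \ref{supp}. Thus Assumption \ref{A3}(i) holds and (b) is proved. Part (c) is Proposition \ref{generic} below.
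\end{proof}

\section{Convergence of the moment hierarchy}

For $L>0$, let $\cA_L$ be the weak closure, among measures on $K$, of the positive continuous axisymmetric functions having the fluxes of $M_-$ and $D(f)\le L$. It is compact by \eqref{key}.

\begin{lem}\label{AL}
Every $\mu\in\cA_L$ is absolutely continuous, and $\bigcap_{L>0}\cA_L=\{M_-,M_+\}$.
\end{lem}

\begin{proof}
For measures $\mu,\tilde\mu$, let $\Gamma(\mu,\tilde\mu)$ be the image of $2\ell\,d\mu(v)\,d\tilde\mu(v_*)\,d\sigma$ under $(v,v_*,\sigma)\mapsto v'$, with no admissibility constraint. Multiply \eqref{elem} by a continuous function $0\le\chi(v)\le1$, integrate, use \eqref{m}, and pass to the limit. This gives
\[
\int\chi(v)\Big(\int\ell Y\,d\mu(v_*)\Big)d\mu(v)\le A\int\chi\,d\Gamma(\mu,\mu)+\frac{8L}{\log A}.
\]
The inequality extends to Borel $\chi$, and the inner integral is positive by Lemma \ref{supp}. Since $A$ is arbitrary, $\mu\ll\Gamma(\mu,\mu)$. Consequently $\mu\ll\Gamma(\mu,\Gamma(\mu,\mu))$.

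Now $\Gamma(\mu,\mu)$ is a mixture of surface measures on spheres. For a fixed $v$ and a sphere $S$, the map $(v_*,\sigma)\mapsto v'$ is analytic on the connected manifold $(S\setminus\{v\})\times S^2$. Its image has interior points by (G). By Sard's theorem it has rank three somewhere, hence almost everywhere. So it carries surface measure to an absolutely continuous measure. This proves the first assertion.

Let $f\,dv$ belong to every $\cA_L$. It is a weak limit of functions with $D\to0$, for which $\int|ff_*-f'f_*'|\,d\pi\to0$ by the Cauchy--Schwarz inequality. Hence $ff_*=f'f_*'$ for $\pi$-almost every collision. We finish by the classical argument of Boltzmann, as in \cite{De}.

On $\cO\times\cO$, with $\cO$ a small interior ball, $ff_*$ depends only on $g$ and $\ell$. So $(v-v_*)\wedge(\nabla_v-\nabla_{v_*})(ff_*)=0$ in the sense of distributions. Test this against $\chi(v_*)$ with $\int\chi f=1$. We obtain $(v-\bar v)\wedge\nabla f=f\,b(v)$, where $\bar v=\int v\chi f$ and $b$ is affine. If $f\not\equiv0$ on $\cO$, we can choose three noncollinear values of $\bar v$ and solve for $\nabla f$, finding that it is $f$ times a smooth vector field. Thus on $\cO$ the function $f$ is smooth, and either positive or identically zero. By connectedness it is positive throughout the open ball. Then $\log f\in E$, and $f=M_\pm$ by Lemma \ref{ends}.
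\end{proof}

\begin{proof}[Proof of Theorem \ref{thconv}]
The number $C_0=h_--h_+$ does not depend on the closure, and
\begin{equation}\label{Dk}
\iint D\,d\nu^k_x\,dx\le C_0 .
\end{equation}

\emph{Step 1: the fluxes.} Let $\varphi^1,\varphi^2,\dots$ be a basis of the axisymmetric polynomials, and choose $\varphi^i_k\in V_k$ tending to $\varphi^i$ in $C^2$. Put $P^k_i(x)=p^k(x)\cdot\varphi_k^i$. For a.e.\ $x$, this is the common value of $\la v_1\varphi^i_ke^w\ra$ on $\supp\nu^k_x$. By \eqref{key} and \eqref{Dk}, for each $i$ these functions are bounded and equicontinuous on $\RR$, uniformly in $k$.

Regard $P^k=(P^k_i)_i$ as a curve in $\RR^{\mathbb N}$, with a translation-invariant metric for the product topology. The map $P(\mu)=(\int v_1\varphi^i\,d\mu)_i$ is continuous, and it is injective on absolutely continuous axisymmetric measures. Put $P_\pm=P(M_\pm)$, and note that $P^k(\pm\infty)\to P_\pm$.

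\emph{Step 2: the translations.} Fix $\epsilon<\frac1{10}{\rm dist}(P_-,P_+)$. By Lemma \ref{AL} and compactness, $P(\cA_L)$ lies within $\epsilon/2$ of $\{P_-,P_+\}$ for small $L$. By \eqref{Dk}, for large $k$ the set where $P^k$ is farther than $\epsilon$ from $\{P_-,P_+\}$ has measure at most $C_0/L$. By equicontinuity, the set where it is farther than $2\epsilon$ is covered by a bounded number of unit intervals.

After passing to a subsequence, these intervals form finitely many clusters of bounded diameter whose mutual distances tend to infinity. On each complementary interval $P^k$ stays within $2\epsilon$ of one of $P_\pm$. It is near $P_-$ on the first of these and near $P_+$ on the last. So some cluster has $P_-$ on its left and $P_+$ on its right. Translate this cluster to the origin. A subsequence of $P^k$ then converges locally uniformly to a uniformly continuous curve $\bar P$, which is within $2\epsilon$ of $P_\pm$ for $\pm x$ large.

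\emph{Step 3: the limit.} Let $\mathfrak m^k$ be the image of $dx\otimes\nu^k_x$ under $(x,w)\mapsto(x,e^wdv)$. It gives mass at most $C_0/L$ to the complement of $\RR\times\cA_L$, for every $L>0$. So a subsequence converges weakly, locally in $x$, to a measure $\mathfrak m$ with first marginal $dx$ and the same bounds. We have $P(\mu)=\bar P(x)$ for $\mathfrak m$-almost every $(x,\mu)$. By Lemma \ref{AL} and the injectivity of $P$, the measure $\mathfrak m$ is carried by a graph $x\mapsto f(x)\in L^1(K)$.

For a polynomial $\varphi$, the functional $\mu\mapsto\la\varphi Q(\mu)\ra$ is quadratic, with a bounded kernel that is continuous where $Y>0$. It is therefore weakly continuous at absolutely continuous measures. By \eqref{key} and \eqref{Dk}, this functional and the mass are uniformly integrable with respect to $\mathfrak m^k$ on bounded $x$-intervals. The same bounds let us replace $\varphi^i_k$ by $\varphi^i$ in the collision term. Hence $f^k\to f$ weakly, $f\in L^1_{\rm loc}(\RR;L^1(K))$, and $\bar P_i'=\la\varphi^iQ(f)\ra$.

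Finally, for each $L>0$ we have $f(x)\in\cA_L$ outside a set of finite measure. Since $\bar P=P(f)$ is uniformly continuous, its distance from $\{P_-,P_+\}$ tends to zero as $|x|\to\infty$. By Step 2, $\bar P(\pm\infty)=P_\pm$.
\end{proof}

\appendix
\section{Generic closures have no contact states}\label{app}

Let $\mathcal X$ be the Banach space of real axisymmetric power series $\sum c_\alpha v^\alpha$ with norm $\sum|c_\alpha|(2R)^{|\alpha|}$. Polynomials are dense in it. Each $\phi=(\phi_1,\dots,\phi_r)\in\mathcal X^r$ that is linearly independent modulo $E$ defines a closure $V=E\oplus{\rm span}\{\phi_l\}$ of dimension $N=r+3$. Such tuples form an open dense set.

\begin{prop}\label{generic}
For each $R$ and $r$ there is a residual set of $\phi\in\mathcal X^r$ whose closures have no contact states, for any $M_-$ with $R_0(M_-)\le R$.
\end{prop}

\begin{proof}
Use coordinates $\lambda=(u,z)\in\RR^3\times\RR^r$ on $V$, relative to the basis $1,v_1,|v|^2,\phi_1,\dots,\phi_r$. The mass flux $\psi$ is the first component of $F$.

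By the curve selection lemma \cite{BM}, a nonisolated point of a real analytic set lies on a nonconstant analytic arc in that set. So a contact state gives an arc on which $F$ is constant and $\psi=j_0\ne0$. On this arc $\lambda\cdot F$ is constant as well, since its derivative is $F\cdot\lambda'=\psi'=0$. The arc meets $E$ in at most the two points $w_\pm$. With $k=N+2$, we thus find distinct $\lambda_1,\dots,\lambda_k$, with all $z_i\ne0$ and $\psi(\lambda_1)\ne0$, at which the map
\[
\Theta(\phi,\lambda_1,\dots,\lambda_k)=\Big(F(\lambda_i)-F(\lambda_1),\ (\lambda_i-\lambda_1)\cdot F(\lambda_1)\Big)_{2\le i\le k}
\]
vanishes. We show that generic $\phi$ admit no such configuration.

We claim that if the $\phi_l$ are polynomials, then $\Theta$ is a submersion at each such zero. First we show that variations of $\phi$ produce arbitrary variations of $(F(\lambda_i))_{1\le i\le k}$. Suppose that $\sum_i\xi_i\cdot F(\lambda_i)$ is stationary with respect to $\phi$. Let $w_i,m_i\in V$ have coordinates $\lambda_i,\xi_i$, and let $\xi_{il}$ be the coefficient of $\phi_l$ in $m_i$. Since $\xi_i\cdot F(\lambda_i)=\la v_1m_ie^{w_i}\ra$, varying $\phi_l$ gives
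\[
\sum_i(\xi_{il}+z_{il}m_i)e^{w_i}\equiv0\quad\text{for each }l .
\]
The differences $w_i-w_{i'}$ are nonconstant, because the $w_i$ are distinct and have the same nonzero mass flux. Exponentials of polynomials with nonconstant differences are linearly independent over the polynomials; this follows from the classical one-variable fact by restriction to a generic line. So $\xi_{il}+z_{il}m_i\equiv0$ for all $i$ and $l$. Choosing $l$ with $z_{il}\ne0$ shows that $m_i$ is constant. Then all $\xi_{il}$ vanish, and so $m_i=0$, as required.

Next add a constant to one $w_i$, $i\ge2$, and vary $\phi$ so that all the fluxes are unchanged to first order. Only the component $(\lambda_i-\lambda_1)\cdot F(\lambda_1)$ of $\Theta$ changes, and it does so at the rate $\psi(\lambda_1)\ne0$. This proves the claim.

Exhaust the configurations of distinct $\lambda_i$ with $z_i\ne0$ by an increasing sequence of compact sets $\mathcal C_\iota$. Let $\mathcal B_\iota$ be the closed set of $\phi$ for which $\Theta$ has a zero in $\mathcal C_\iota$ with $|\psi(\lambda_1)|\ge1/\iota$. Take any polynomial tuple $\phi^0$, independent modulo $E$. Its set of such zeros is compact. By the claim, there is a finite-dimensional subspace $\mathcal Y\subset\mathcal X^r$ such that the restriction of $\Theta$ to $(\phi^0+\mathcal Y)\times\RR^{kN}$ is a submersion near these zeros. There its zero set is a manifold of dimension
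\[
\dim\mathcal Y+kN-(k-1)(N+1)=\dim\mathcal Y-1,
\]
whose projection to $\phi^0+\mathcal Y$ is a null set. By compactness of $\mathcal C_\iota$, almost every $\phi\in\phi^0+\mathcal Y$ close to $\phi^0$ lies outside $\mathcal B_\iota$. Polynomial tuples are dense, so each $\mathcal B_\iota$ is nowhere dense. The proposition follows.
\end{proof}

\begin{thebibliography}{CMR}\small

\bibitem[AR]{AR} V. Agostiniani and R. Rossi, \emph{Singular vanishing-viscosity limits of gradient flows: the finite-dimensional case}, J. Differential Equations 263 (2017).

\bibitem[AN]{AN} L. Arkeryd and A. Nouri, \emph{$L^1$ solutions to the stationary Boltzmann equation in a slab}, Ann. Fac. Sci. Toulouse Math. 9 (2000).

\bibitem[Ba]{Ba} J. B\"arlin, \emph{Nonlocalized damping estimates for hyperbolic systems of balance laws in one space dimension}, arXiv:2604.27877.

\bibitem[BM]{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).

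\bibitem[BR]{BR} G. Boillat and T. Ruggeri, \emph{On the shock structure problem for hyperbolic system of balance laws and convex entropy}, Contin. Mech. Thermodyn. 10 (1998).

\bibitem[Ca]{Ca} R. Caflisch, \emph{Navier--Stokes and Boltzmann shock profiles for a model of gas dynamics}, Comm. Pure Appl. Math. 32 (1979).

\bibitem[CN]{CN} R. Caflisch and B. Nicolaenko, \emph{Shock profile solutions of the Boltzmann equation}, Comm. Math. Phys. 86 (1982).

\bibitem[Cai]{Cai} Z. Cai, \emph{Moment method as a numerical solver: challenge from shock structure problems}, arXiv:2006.11115.

\bibitem[CMR]{CMR} F. Conforto, A. Mentrelli and T. Ruggeri, \emph{Shock structure and multiple sub-shocks in binary mixtures of Eulerian fluids}, Ric. Mat. 66 (2017).

\bibitem[De]{De} L. Desvillettes, \emph{Convergence to equilibrium in large time for Boltzmann and B.G.K. equations}, Arch. Rational Mech. Anal. 110 (1990).

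\bibitem[DL]{DL} R. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989).

\bibitem[DY]{DY} A. Dressel and W.-A. Yong, \emph{Existence of traveling-wave solutions for hyperbolic systems of balance laws}, Arch. Ration. Mech. Anal. 182 (2006).

\bibitem[FL]{FL} K. O. Friedrichs and P. D. Lax, \emph{Systems of conservation equations with a convex extension}, Proc. Nat. Acad. Sci. USA 68 (1971).

\bibitem[Go]{Go} S. K. Godunov, \emph{An interesting class of quasilinear systems}, Dokl. Akad. Nauk SSSR 139 (1961).

\bibitem[Ju]{Ju} M. Junk, \emph{Domain of definition of Levermore's five-moment system}, J. Stat. Phys. 93 (1998).

\bibitem[Le]{Le} C. D. Levermore, \emph{Moment closure hierarchies for kinetic theories}, J. Stat. Phys. 83 (1996).

\bibitem[LM]{LM} C. D. Levermore and W. Morokoff, \emph{The Gaussian moment closure for gas dynamics}, SIAM J. Appl. Math. 59 (1998).

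\bibitem[Li]{Li} T.-P. Liu, \emph{Hyperbolic conservation laws with relaxation}, Comm. Math. Phys. 108 (1987).

\bibitem[LY]{LY} T.-P. Liu and S.-H. Yu, \emph{Boltzmann equation: micro-macro decompositions and positivity of shock profiles}, Comm. Math. Phys. 246 (2004).

\bibitem[MaZ]{MaZ} C. Mascia and K. Zumbrun, \emph{Pointwise Green's function bounds and stability of relaxation shocks}, Indiana Univ. Math. J. 51 (2002).

\bibitem[MTZ]{MTZ} G. M\'etivier, B. Texier and K. Zumbrun, \emph{Existence of quasilinear relaxation shock profiles}, arXiv preprint (2009).

\bibitem[MZ]{MZ} G. M\'etivier and K. Zumbrun, \emph{Existence of semilinear relaxation shocks}, J. Math. Pures Appl. 92 (2009).

\bibitem[Mo]{Mo} M. S. Mock, \emph{A topological degree for orbits connecting critical points of autonomous systems}, J. Differential Equations 38 (1980).

\bibitem[Ra]{Ra} P. Rabinowitz, \emph{Minimax methods in critical point theory with applications to differential equations}, CBMS Regional Conf. Ser. 65, AMS, 1986.

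\bibitem[SX]{SX} S. Schecter and G. Xu, \emph{Morse theory for Lagrange multipliers and adiabatic limits}, J. Differential Equations 257 (2014).

\bibitem[Sm]{Sm} J. Smoller, \emph{Shock waves and reaction-diffusion equations}, Springer, 1983.

\bibitem[YaZ]{YaZ} Z. Yang and K. Zumbrun, \emph{Stability of hydraulic shock profiles}, Arch. Ration. Mech. Anal. 235 (2020).

\bibitem[YZ]{YZ} W.-A. Yong and K. Zumbrun, \emph{Existence of relaxation shock profiles for hyperbolic conservation laws}, SIAM J. Appl. Math. 60 (2000).

\end{thebibliography}

\end{document}
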